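\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\title{Marton's Conjecture in $\F_2^n$ with Exponent Below Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gowers, Green, Manners and Tao proved Marton's conjecture that a set $A\subseteq\F_2^n$ with $|A+A|\le K|A|$ lies in at most $2K^C$ cosets of a subspace of size at most $|A|$. Their exponent was $C=12$, which Liao lowered to $9$. We prove the statement with $C=2.986$. We also lower the constant in the entropic form of the conjecture from $10$ to $3.16$, and to $2.84$ for identically distributed variables; neither can be less than $2.34$. The results follow from an inequality between the entropic doubling of a random variable and the slopes of a canonical flag of subspaces attached to it.
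\end{abstract}

\section{Introduction}

Marton's conjecture, also called the polynomial Freiman--Ruzsa conjecture (see \cite{Ruzsa}), says that a set with small doubling is close to a subspace, with only polynomial losses. Over $\F_2$ it reads as follows.

\begin{conjecture}\label{conj:cover}
There is a constant $C$ such that every nonempty $A\subseteq\F_2^n$ with $|A+A|\le K|A|$ is contained in at most $2K^C$ translates of a subspace of size at most $|A|$.
\end{conjecture}

Gowers, Green, Manners and Tao \cite{GGMT} proved this with $C=12$. Liao \cite{Liao} refined their argument and obtained $C=9$. In the other direction, Green and Tao \cite{GT} used Hamming balls to show that $C\ge1.466$ is necessary. Our main result brings the exponent below three. We do not determine its optimal value.

\begin{theorem}\label{thm:cover}
Conjecture~\ref{conj:cover} holds with $C=2.986$.
\end{theorem}

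Like the earlier proofs, ours works with the entropic Ruzsa distance
\[
\dd[\bX;\bY]:=\HH(\bX'+\bY')-\tfrac12\bigl(\HH(\bX)+\HH(\bY)\bigr),
\]
in which $\bX',\bY'$ are independent and distributed as $\bX,\bY$. Green, Manners and Tao \cite{GMT} showed that Conjecture~\ref{conj:cover} is equivalent, up to the value of the constant, to the following statement.

\begin{conjecture}\label{conj:ent}
There is a constant $C'$ such that any two random variables $\bA,\bB$ on $\F_2^n$ satisfy $\dd[\bA;\bU_V]+\dd[\bB;\bU_V]\le C'\,\dd[\bA;\bB]$ for some subspace $V$.
\end{conjecture}

\noindent
This was proved with $C'=11$ in \cite{GGMT} and with $C'=10$ in \cite{Liao}. Here we come fairly close to the best constant.

\begin{theorem}\label{thm:ent}
Conjecture~\ref{conj:ent} holds with $C'=3.16$. For identically distributed $\bA,\bB$ it holds with $C'=2.84$ and fails with $C'=2.34$.
\end{theorem}

The subspace in Theorem~\ref{thm:ent} is canonical, so it respects symmetries. This gives the next statement. The proof in \cite{Liao} yields its inequality with exponent $8$.

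\begin{theorem}\label{thm:inv}
Let $A\subseteq\F_2^n$ be nonempty with $|A+A|\le K|A|$. There are a subspace $V$ and a point $x$ such that $|A\cap(V+x)|^2\ge K^{-2.84}|A||V|$, and $V$ is invariant under the linear part of every affine bijection that preserves $A$.
\end{theorem}

\paragraph{Notation.} Logarithms are to base $2$, and $\HH$ is Shannon entropy. Random variables take finitely many values and are printed in bold, and $\bU_S$ is uniform on $S$. The letter $G$ stands for a vector space over $\F_2$, and $n$ for its dimension. We write $x_+=\max(x,0)$ and
\[
\varphi(s):=s(1-s).
\]
All finite decimals are exact numbers.

\section{Recap of the Earlier Proofs}

The proof in \cite{GGMT} repeatedly replaces a pair of independent variables $\bX,\bY$ by sums, such as $\bX+\bY$, or by fibres, such as $\bX$ conditioned on $\bX+\bY$. On average this does not increase the distance. Indeed, the fibring lemma \cite[Corollary 4.2]{GGMT} gives
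\begin{equation}\label{eq:fibring}
2\,\dd[\bX;\bY]\ \ge\ \dd[\bX+\bY;\bX+\bY]+\dd\bigl[(\bX\mid\bX+\bY);(\bX\mid\bX+\bY)\bigr],
\end{equation}
where the last term is averaged over two independent values of the condition. When \eqref{eq:fibring} is nearly tight, an ``endgame'' based on the entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT} shows that a sum of two fibres has small doubling. Each replacement moves the variables away from the original ones by an amount proportional to $\dd[\bX;\bY]$, and the final constant is the total of these costs. Liao \cite{Liao} lowered the cost of the endgame and measured the costs by a divergence better suited to covering.

We change the accounting. A random variable on $G$ has $n$ \emph{slopes} in $[0,1]$, which add up to its entropy, and we measure its distance from subspaces by the sum of $\varphi$ over the slopes. It is enough to treat variables whose slopes all equal one number $\theta$. For a nearly extremal variable of this kind, with doubling $kn$, the slopes of the sum and of the fibres are close to $\theta+k$ and $\theta-k$. Since $\varphi(\theta+k)+\varphi(\theta-k)=2\varphi(\theta)-2k^2$, the linear costs cancel. The endgame only has to pay for the quadratic term.

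The closest work in method is that of Park \cite{Park}, which builds on Cohen and Zakharov \cite{CZ} and concerns sets of moderate doubling. Park works with weighted families of distributions, and his ``sparsity'' is an upper bound on the largest slope. He also runs the endgame on the family of fibres, and tests subspaces built from some members of a family against a fresh member. We use all of these ideas. Those papers use the theorem of \cite{GGMT} as a tool and do not improve its constant. The flag defined below is an instance of the Harder--Narasimhan filtration \cite{HN}. Splitting along it was suggested by the treatment of lattices in \cite{RS}, and the choice of $\varphi$ by polarization of the erasure channel \cite{Arikan}.

From the literature we need Conjecture~\ref{conj:ent} with $C'=11$ \cite[Theorem 1.8]{GGMT}, although any constant would do. We also need three standard facts, for which see \cite[Appendix A]{GGMT}. The first is the triangle inequality for $\dd$. The second is submodularity: if each of $\bZ_1,\bZ_2$ determines $\bZ_0$, then
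\begin{equation}\label{eq:submod}
\HH(\bZ_0)+\HH(\bZ_1,\bZ_2)\le\HH(\bZ_1)+\HH(\bZ_2).
\end{equation}
The third is the Kaimanovich--Vershik inequality: for independent $\bX,\bY,\bZ$,
\begin{equation}\label{eq:KV}
\HH(\bX+\bY+\bZ)+\HH(\bX)\le\HH(\bX+\bY)+\HH(\bX+\bZ).
\end{equation}

\section{Sources and Their Slopes}\label{sec:slopes}

A \emph{source} $X$ on $G$ is a $G$-valued random variable $\bX$ together with a jointly distributed \emph{label} $\bL$. Its entropy is $h(X):=\HH(\bX\mid\bL)$. A random variable is a source with constant label. We identify sources that differ by a translation depending on the label.

Given sources $X,Y$, sample $(\bX,\bL)$ and $(\bY,\bL')$ from them independently, even when $X=Y$. The \emph{sum} $X+Y$ is $\bX+\bY$ with label $(\bL,\bL')$. The \emph{fibre} $X\wedge Y$ is $\bX$ with label $(\bL,\bL',\bX+\bY)$. Put
\begin{equation}\label{eq:dist}
\dd[X;Y]:=h(X+Y)-\frac{h(X)+h(Y)}2=\frac{h(X)+h(Y)}2-h(X\wedge Y).
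\end{equation}
We have $h(X+Y)\ge\max(h(X),h(Y))$, so $\dd[X;Y]\ge\frac12|h(X)-h(Y)|$. Inequality \eqref{eq:fibring} extends to sources:
\begin{equation}\label{eq:fib}
2\,\dd[X;Y]\ge\dd[X+Y;X+Y]+\dd[X\wedge Y;X\wedge Y].
\end{equation}
To see this, take two independent samples from each source and condition on all labels. By \eqref{eq:dist}, inequality \eqref{eq:fib} just says that $\HH(\bX_1+\bY_2\mid\bX_1+\bY_1+\bX_2+\bY_2)\ge\HH(\bX_1+\bY_2\mid\bX_1+\bY_1,\bX_2+\bY_2)$.

A \emph{mixture} of finitely many sources $X^\omega$ draws a random index $\omega$, samples from $X^\omega$, and appends $\omega$ to the label. We write $\mix(X,Y)$ for the mixture of $X$ and $Y$ with equal weights.

For a subspace $V\le G$, the \emph{quotient} $X_{G/V}$ is $\bX\bmod V$ with label $\bL$. The \emph{restriction} $X_V$ has label $(\bL,\bX\bmod V)$, and its value is $\bX$ translated into $V$ by a fixed representative of its coset. Thus $h(X)=h(X_V)+h(X_{G/V})$. Both operations commute with mixtures, and quotients commute with sums. The \emph{blocks} of $X$ along a flag $0=V_0\le\dots\le V_r=G$ are the sources $X_j:=(X_{V_j})_{V_j/V_{j-1}}$.

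\begin{lemma}\label{lem:split}
Let $V,W\le G$, and let $X,Y,X^1,\dots,X^m$ be sources on $G$.
\begin{enumerate}
\item[(a)] $h(X_V)+h(X_W)\le h(X_{V\cap W})+h(X_{V+W})$.
\item[(b)] $h((X+Y)_V)\ge h(X_V+Y_V)\ge h(X_V)$, and $h((X\wedge Y)_V)=h(X_V\wedge Y_V)$.
\item[(c)] Along any flag, $h(X^1+\dots+X^m)\ge\sum_j h(X^1_j+\dots+X^m_j)$. In particular, $\dd[X;Y]\ge\sum_j\dd[X_j;Y_j]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Condition on all labels. For (a), apply \eqref{eq:submod} to $\bX\bmod V$ and $\bX\bmod W$. Each determines $\bX\bmod(V+W)$, and together they determine $\bX\bmod(V\cap W)$. For (b), the cosets of $V$ containing the summands determine the coset containing the sum, and conditioning does not increase entropy. The equality holds because $\bX+\bY$ and $\bX\bmod V$ determine $\bY\bmod V$. The first inequality in (b) holds for $m$ summands for the same reason, and iterating it along the flag gives (c).
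\end{proof}

Let $f$ be the least concave function on $[0,n]$ with $f(\dim V)\ge h(X_V)$ for all $V\le G$. The \emph{slopes} of $X$ are the numbers $s_i(X):=f(i)-f(i-1)$ for $1\le i\le n$. They are non-increasing, lie in $[0,1]$, and add up to $h(X)$. We call $X$ \emph{semistable} if they are all equal. Define
\[
\varphi(X):=\sum_i\varphi(s_i(X)).
\]
Maximizing $f(x)-\theta x$ gives, for every real $\theta$,
\begin{align}
\sum_i(s_i(X)-\theta)_+&=\max_V\bigl(h(X_V)-\theta\dim V\bigr),\label{eq:upper}\\
\sum_i(\theta-s_i(X))_+&=\max_V\bigl(\theta\dim(G/V)-h(X_{G/V})\bigr).\label{eq:lower}
\end{align}
The two maxima are attained at the same subspaces. In particular, all slopes are at most $\theta$ if and only if $h(X_V)\le\theta\dim V$ for every $V$, and this property passes to restrictions. Likewise, all slopes are at least $\theta$ if and only if $h(X_{G/V})\ge\theta\dim(G/V)$ for every $V$, and this property passes to quotients.

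\begin{lemma}\label{lem:HN}
Let $X$ be a source on $G$.
\begin{enumerate}
\item[(a)] There is a flag, the \emph{canonical flag} of $X$, whose blocks are semistable with strictly decreasing slopes. The slopes of these blocks, taken together, are the slopes of $X$.
\item[(b)] Along any flag, $\sum_j\varphi(X_j)\le\varphi(X)$.
\item[(c)] Suppose that $X$ is semistable with slope $s$. If the blocks along a flag have dimensions $n_1,\dots,n_r$, and $t_1\ge\dots\ge t_r$, then $\sum_jt_jh(X_j)\le s\sum_jt_jn_j$.
\item[(d)] $\varphi(X)\le\min_V2\,\dd[X;\bU_V]\le2\varphi(X)$, and there is a largest subspace attaining the minimum.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) By Lemma~\ref{lem:split}(a), the maximizers in \eqref{eq:upper} are closed under sums and intersections. If $\theta$ is not a slope, they all have dimension $\#\{i:s_i(X)>\theta\}$, so there is exactly one. Let $V,W$ be the maximizers for two such values $\theta>\theta'$, and let $m=\dim V/(V\cap W)$. Then
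\[
\theta m\le h(X_V)-h(X_{V\cap W})\le h(X_{V+W})-h(X_W)\le\theta'm,
\]
so $m=0$. Hence these maximizers form a flag, whose members realize the vertices of the graph of $f$. Each block is semistable with the stated slope, because $f$ is linear between consecutive vertices and $h(X_U)\le f(\dim U)$ for all $U$.

(b) It suffices to treat a flag $0\le V\le G$. For every $W$ we have $h(X_W)\le h(X_{W\cap V})+\bigl(h(X_{W+V})-h(X_V)\bigr)$. So the quantity \eqref{eq:upper} for $X$ is at most the sum of the same quantities for $X_V$ and $X_{G/V}$. Now use $\varphi(s)=s-2\int_0^1(s-\theta)_+\,d\theta$.

(c) The partial sums of $h(X_j)-sn_j$ are non-positive and the full sum is zero. Sum by parts.

(d) We have
\begin{equation}\label{eq:dU}
2\,\dd[X;\bU_V]=h(X)+\dim V-2h(X_V).
\end{equation}
So the minimizers are the maximizers in \eqref{eq:upper} for $\theta=\frac12$, and their sum is the largest one. The minimum equals $\sum_i\min(s_i(X),1-s_i(X))$, and $\varphi(s)\le\min(s,1-s)\le2\varphi(s)$.
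\end{proof}

We can now state the inequality behind all our results.

\begin{theorem}\label{thm:main}
Every source $X$ satisfies $\dd[X;X]\ge0.705\,\varphi(X)$.
\end{theorem}

Let $c_*$ be the infimum of $\dd[X;X]/\varphi(X)$ over all sources with $\varphi(X)>0$, in all dimensions. We first check that $c_*>0$. Let $X^l$ be the distribution of $\bX$ given $\bL=l$. There is an $l$ with $\mathbb E_{l'}\dd[X^l;X^{l'}]\le\dd[X;X]$, and hence an $l'$ with $\dd[X^l;X^{l'}]\le\dd[X;X]$. By \cite[Theorem 1.8]{GGMT}, some $V$ satisfies $\dd[X^l;\bU_V]\le11\,\dd[X;X]$. The triangle inequality gives $\dd[X;\bU_V]\le12\,\dd[X;X]$. By Lemma~\ref{lem:HN}(d), $c_*\ge1/24$.

From now on we fix
\[
c:=\min(c_*,0.705),\qquad\lambda:=c/0.705\in(0,1],\qquad\psi(s):=s+c\varphi(s).
\]
By \eqref{eq:dist}, every source satisfies
\begin{equation}\label{eq:hyp}
h(X+X)\ge\sum_i\psi(s_i(X)),\qquad h(X\wedge X)\le\sum_i\bigl(s_i(X)-c\varphi(s_i(X))\bigr).
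\end{equation}
In the next two sections we use \eqref{eq:hyp} to prove that $c_*>c$. This forces $\lambda=1$.

\section{Bounds for Two Sources}

This section turns \eqref{eq:hyp} into bounds for the distance between different sources. They are needed both in the endgame and for covering. We begin by showing how such a bound moves the extreme slopes.

\begin{lemma}\label{lem:move}
Let $\gamma,m\in[0,1]$. Suppose that $\dd[X';Y']\ge\gamma\varphi(\mix(X',Y'))$ whenever $(X',Y')$ has the form $(X_V,Y_V)$ or $(X_{G/V},Y_{G/V})$.
\begin{itemize}
\item If all slopes of $\mix(X,Y)$ are at least $m$, then all slopes of $X+Y$ are at least $m+\gamma\varphi(m)$.
\item If all slopes of $\mix(X,Y)$ are at most $m$, then all slopes of $X\wedge Y$ are at most $m-\gamma\varphi(m)$.
\end{itemize}
In particular, this applies with $X=Y$ and $\gamma=c$.
\end{lemma}
\begin{proof}
Both functions $s\pm\gamma\varphi(s)$ are non-decreasing on $[0,1]$. In the first case the slopes $q_i$ of $\mix(X,Y)_{G/V}$ are at least $m$, so
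\[
h((X+Y)_{G/V})\ge\sum_i(q_i+\gamma\varphi(q_i))\ge(m+\gamma\varphi(m))\dim(G/V).
\]
In the second case, \eqref{eq:dist} and Lemma~\ref{lem:split}(b) give $h((X\wedge Y)_V)\le(m-\gamma\varphi(m))\dim V$ in the same way.
\end{proof}

\begin{lemma}\label{lem:mix}
All sources $X,Y$ on $G$ satisfy $\dd[X;Y]\ge0.634\lambda\,\varphi(\mix(X,Y))$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the infimum of $\dd[X;Y]/\varphi(\mix(X,Y))$ over all pairs for which the denominator is positive. The example $X=Y=\mix(0,\bU_{\F_2})$ shows that $\gamma\le1$. Splitting along the canonical flag of $\mix(X,Y)$ shows that the infimum is approached by pairs whose mixture is semistable, with some slope $m\in(0,1)$.

For such a pair write $p=\varphi(m)$ and $\dd[X;Y]=n\gamma p+\xi$, where $\xi\ge0$. By Lemma~\ref{lem:move}, the slopes of $X+Y$ are at least $m+\gamma p$, and by \eqref{eq:dist} they exceed this value by $\xi$ in total. Similarly, the slopes of $X\wedge Y$ are at most $m-\gamma p$ and fall short of it by $\xi$ in total. Since $\varphi$ is $1$-Lipschitz on $[0,1]$, inequality \eqref{eq:fib} yields
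\[
2n\gamma p+2\xi\ge c\bigl(\varphi(X+Y)+\varphi(X\wedge Y)\bigr)\ge2cn(p-\gamma^2p^2)-2c\xi.
\]
Use $p\le\frac14$ and let $\xi/(np)\to0$ to get $\gamma+c\gamma^2/4\ge c$. As $0.634+0.705\cdot0.634^2/4<0.705$, it follows that $\gamma\ge0.634\lambda$.
\end{proof}

The next bound is stronger when the entropies differ. If $Y$ is uniform on a subspace and $X$ is semistable with slope $s$, then $h(X\wedge Y)\le s\,h(Y)$. For $\lambda=1$ the lemma extends this to every $Y$, with an error term.

\begin{lemma}\label{lem:bilinear}
If $X$ is semistable with slope $s$ and $Y$ is any source on the same space, then
\[
\dd[X;Y]\ge\lambda\left(\frac{h(X)+h(Y)}2-s\,h(Y)-\frac{\varphi(X)+\varphi(Y)}5\right).
\]
\end{lemma}
\begin{proof}
First let $Y$ be semistable too, with slope $t$. The claim is then symmetric, so assume $s\ge t$. Put
\[
m=\frac{s+t}2,\qquad e=\frac{s-t}2,\qquad p=\varphi(m),\qquad d=\frac{\dd[X;Y]}n,\qquad\gamma=0.634\lambda.
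\]
Since $m-st=p+e^2$ and $\varphi(s)+\varphi(t)=2(p-e^2)$, we must show that
\begin{equation}\label{eq:goal}
d\ge\lambda(0.6p+1.4e^2).
\end{equation}
We know that $d\ge e$, and Lemma~\ref{lem:mix} gives $d\ge\gamma p$. A third bound comes from replacing $Y$ by $Y+Y$, or $X$ by $X\wedge X$. Note that $h(X+Y)-h(X)=n(d-e)$. We have
\begin{equation}\label{eq:two}
h(X+Y+Y)-h(X)\le2n(d-e),\qquad h((X\wedge X)+Y)-h(X\wedge X)\le2n(d-e).
\end{equation}
The first inequality is \eqref{eq:KV}. The second follows from subadditivity of entropy and the identity $\HH(\bX_1+\bY\mid\bX_1+\bX_2)=\HH(\bX_1+\bY,\bX_2+\bY)-\HH(\bX_1+\bX_2)$, conditioned on all labels.

Let $k_s=c\varphi(s)$ and $k_t=c\varphi(t)$. By Lemma~\ref{lem:move}, all slopes of $\mix(X,Y+Y)$ are at least $m+k_t/2$, and all slopes of $\mix(X\wedge X,Y)$ are at most $m-k_s/2$. Apply Lemmas~\ref{lem:move} and~\ref{lem:mix} to these two pairs. The left side of the second inequality in \eqref{eq:two} equals $h(Y)-h((X\wedge X)\wedge Y)$, so we get
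\[
2d\ge e+\frac{k_t}2+\gamma\varphi\Bigl(m+\frac{k_t}2\Bigr),\qquad
2d\ge e+\frac{k_s}2+\gamma\varphi\Bigl(m-\frac{k_s}2\Bigr).
\]
Now $k_s+k_t=2c(p-e^2)$, $(k_s-k_t)(1-2m)=2ce(1-4p)$, and $k_s^2+k_t^2\le\frac c4(k_s+k_t)$. Adding the two bounds and using $\gamma c\le0.447\lambda$, we obtain
\begin{align*}
4d&\ge2e+c\Bigl(1-\frac{\gamma c}8\Bigr)(p-e^2)+2\gamma p-\gamma ce(1-4p)\\
&\ge\lambda\bigl(1.933p+(1.553+1.788p)e-0.665e^2\bigr).
\end{align*}
By Lemma~\ref{lem:poly} in the appendix, one of our three bounds implies \eqref{eq:goal}.

For general $Y$ we induct on $n$. If $Y$ is not semistable, split both sources along the canonical flag of $Y$. The block $Y_j$ has smaller dimension and is semistable, with slope $t_j$ say. The induction hypothesis, with the roles of the sources exchanged, gives
\[
\dd[X_j;Y_j]\ge\lambda\left(\frac{h(X_j)+h(Y_j)}2-t_jh(X_j)-\frac{\varphi(X_j)+\varphi(Y_j)}5\right).
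\]
Sum over $j$. The claim follows from Lemma~\ref{lem:split}(c) and Lemma~\ref{lem:HN}(b),(c).
\end{proof}

\section{New Bound for the Entropic Variant}

The endgame adds samples that come from one and the same fibre, whereas \eqref{eq:hyp} concerns independent labels. To keep track of both, we define a \emph{family} $P$ to be a finite collection of sources $P^\omega$ on $G$ together with a probability distribution on the indices $\omega$. When $P$ is used as a source, we mean the mixture of its members. Restrictions and quotients are taken member by member. Let $P^*$ be the family with members $P^\omega+P^\omega$ and the same weights. Thus the two summands share their index in $P^*$, and have independent indices in $P+P$. By Lemma~\ref{lem:split}(b) and the definitions,
\begin{equation}\label{eq:dom}
(P^*)_{G/V}=(P_{G/V})^*,\qquad h((P^*)_{G/V})\ge h(P_{G/V}),\qquad h((P^*)_V)\ge h(P_V).
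\end{equation}

Our endgame applies the argument of \cite[Lemma A.2]{GGMT} twice in succession.

\begin{lemma}\label{lem:endgame}
Let $X$ be a source, and let $P$ be the family of conditional distributions of $X\wedge X$ given its label. Then
\[
11\,h\bigl((X+X)\wedge(X+X)\bigr)\ge8h(P+P)+2h(P^*+P^*)+h(P^{**}+P^{**}).
\]
\end{lemma}
\begin{proof}
Take independent samples $(\bX_i,\bL_i)$ from $X$ for $1\le i\le4$, and let $\bS=\bX_1+\bX_2+\bX_3+\bX_4$. Throughout the proof we condition on $(\bL_1,\dots,\bL_4,\bS)$ without showing this in the notation. Let $\bW=\bX_1+\bX_2$ and $\bR_0=\bX_1+\bX_3$. Then $\bR_0+\bW=\bX_2+\bX_3$, so by symmetry
\[
\HH(\bW)=\HH(\bR_0)=\HH(\bR_0+\bW)=a,\qquad\text{where }a:=h\bigl((X+X)\wedge(X+X)\bigr).
\]
Define $\bR_{j+1}=\bR_j+\bR_j'$, where $\bR_j'$ is a conditionally independent copy of $\bR_j$ given $\bW$. Put
\[
x_j=\tfrac12\bigl(\HH(\bR_j)+\HH(\bR_j+\bW)\bigr),\qquad z_j=\HH(\bR_j\mid\bW).
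\]
Each of the pairs $(\bR_j,\bR_j')$ and $(\bR_j+\bW,\bR_j'+\bW)$ determines $\bR_{j+1}$. Together they determine $(\bR_j,\bR_j',\bW)$, which has entropy $a+2z_j$. By \eqref{eq:submod}, $\HH(\bR_{j+1})\le4x_j-2z_j-a$. The pairs $(\bR_j,\bR_j'+\bW)$ and $(\bR_j+\bW,\bR_j')$ give the same bound for $\HH(\bR_{j+1}+\bW)$. Hence $x_{j+1}\le4x_j-2z_j-a$. Starting from $x_0=a$, we find
\[
z_2\le x_2\le11a-8z_0-2z_1.
\]
Given $\bW$, the variables $\bX_1$ and $\bX_3$ are independent. Their distributions are the members of $P$ with indices $(\bL_1,\bL_2,\bX_1+\bX_2)$ and $(\bL_3,\bL_4,\bX_3+\bX_4)$, and these indices are unconditionally independent. Therefore $z_0=h(P+P)$, $z_1=h(P^*+P^*)$ and $z_2=h(P^{**}+P^{**})$.
\end{proof}

To use this we need $P^*$ to have more entropy than $P$. That fails when the members of $P$ are uniform on subspaces. The next lemma shows that in such cases $\dd[P;P]$ is larger than \eqref{eq:hyp} requires. Put
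\[
\Lambda_0:=\frac{0.295}{0.519},\qquad\eta:=\frac{\lambda-c}{\Lambda_0}=0.519\lambda,
\]
and note that $0.4/0.705<0.568<\Lambda_0<0.569$.

\begin{lemma}\label{lem:family}
For every family $P$ and every $\Lambda\ge\Lambda_0$,
\[
\dd[P;P]+\Lambda\bigl(h(P^*)-h(P)\bigr)\ge\lambda\varphi(P).
\]
\end{lemma}
\begin{proof}
We have $h(P^*)-h(P)=\mathbb E_\omega\dd[P^\omega;P^\omega]\ge c\,\mathbb E_\omega\varphi(P^\omega)$ and $\Lambda c\ge0.4\lambda$. So it is enough to prove
\begin{equation}\label{eq:twolevel}
\dd[P;P]\ge\lambda\bigl(\varphi(P)-0.4\,\mathbb E_\omega\varphi(P^\omega)\bigr).
\end{equation}
Split along the canonical flag of $P$. By Lemma~\ref{lem:split}(c), and by Lemma~\ref{lem:HN}(b) applied to each member, we may assume that $P$ is semistable, with slope $t$.

Fix $\omega$, and take blocks along the canonical flag of $P^\omega$, whose slopes we call $t_j$. For any index $\omega'$, applying Lemma~\ref{lem:bilinear} in each block and summing gives
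\[
\dd[P^\omega;P^{\omega'}]\ge\lambda\left(\frac{h(P^\omega)+h(P^{\omega'})}2-\sum_jt_jh(P^{\omega'}_j)-\frac{\varphi(P^\omega)+\varphi(P^{\omega'})}5\right).
\]
The flag does not depend on $\omega'$. So the sum over $j$ has average $\sum_jt_jh(P_j)$ over $\omega'$, which is at most $t\,h(P^\omega)$ by Lemma~\ref{lem:HN}(c). Averaging over $\omega$ as well gives \eqref{eq:twolevel}.
\end{proof}

We apply this first to the last two terms in Lemma~\ref{lem:endgame}. Define
\[
F(z):=3\psi(z)+\eta(1-cz)\varphi(z).
\]
On $[0,1]$ we have $F''\le-6c+6c\eta<0$. Also $F'(0)=3(1+c)+\eta<6$ and $F'(1)=(3-\eta)(1-c)>0$. So $F$ is concave, increasing and $6$-Lipschitz there.

\begin{lemma}\label{lem:F}
Every family $Q$ satisfies $2h(Q+Q)+h(Q^*+Q^*)\ge\sum_iF(s_i(Q))$.
\end{lemma}
\begin{proof}
Split along the canonical flag of $Q$, using Lemma~\ref{lem:split}(c) for each pair of indices. This reduces the claim to semistable $Q$, with slope $z$. Write $h(Q+Q)=n\psi(z)+\varepsilon$, where $\varepsilon\ge0$. Lemma~\ref{lem:family} gives
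\[
h(Q^*)-nz\ge\eta n\varphi(z)-\varepsilon/\Lambda_0\ge\eta n\varphi(z)-2\varepsilon.
\]
By \eqref{eq:dom}, the slopes of $Q^*$ lie in $[z,1]$. On this interval $\psi$ lies above its chord, that is, $\psi(x)\ge\psi(z)+(1-cz)(x-z)$. So \eqref{eq:hyp} gives
\[
h(Q^*+Q^*)\ge n\psi(z)+\eta n(1-cz)\varphi(z)-2\varepsilon.
\]
Adding $2h(Q+Q)$ finishes the proof.
\end{proof}

We will take $Q=P^*$. Since $F$ is concave, it helps to know that the entropy gained in passing from $P$ to $P^*$ is spread over all the slopes. The following lemma provides this.

\begin{lemma}\label{lem:spread}
Let $0<t<1$ and $\max(\Lambda_0,\lambda t)\le\Lambda\le1$, and put $u=t+(\lambda-c)\varphi(t)/\Lambda$. Let $P$ be a family whose slopes are all at most $t$, and write $h(P)=nt-\xi$. Then $t<u\le1$ and
\[
h(P+P)\ge n\psi(t)+\Lambda\sum_i\bigl(u-s_i(P^*)\bigr)_+-4\xi.
\]
\end{lemma}
\begin{proof}
We have $0<u-t\le0.295(1-t)$, because $\Lambda\ge\lambda t$. Let $V$ attain the maxima \eqref{eq:upper} and \eqref{eq:lower} for $P^*$ with $\theta=u$. Put $Q=P_{G/V}$ and $w=\dim(G/V)$, so that
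\begin{equation}\label{eq:deficit}
\sum_i\bigl(u-s_i(P^*)\bigr)_+=uw-h(Q^*).
\end{equation}
Comparing $V$ with the subspaces containing it shows that all slopes of $Q^*$ are at most $u$. By \eqref{eq:dom}, the slopes $q_i$ of $Q$ are at most $u$ too. By \eqref{eq:lower}, $\sum_i(t-q_i)_+\le\sum_i(t-s_i(P))_+=\xi$.

Lemma~\ref{lem:family} for $Q$ says that
\[
h(Q+Q)+\Lambda h(Q^*)\ge\sum_ig(q_i),\qquad\text{where }g(q):=(1+\Lambda)q+\lambda\varphi(q).
\]
Let $\rho=\psi(t)/t=1+c(1-t)\in[1,2]$. The assumption $\Lambda\ge\lambda t$ implies $\lambda u\le\Lambda+(\lambda-c)(1-t)$. Hence the chord of the concave function $g$ over $[t,u]$ has gradient $1+\Lambda+\lambda(1-t-u)\ge\rho$. Since also $g'\le3$, we have
\[
g(q)\ge g(t)+\rho(q-t)-2(t-q)_+\qquad(0\le q\le u).
\]
As $g(t)-\rho t=\Lambda u$, summing over the $q_i$ gives
\[
h(Q+Q)+\Lambda h(Q^*)\ge\Lambda uw+\rho h(Q)-2\xi.
\]
The slopes of $P_V$ are at most $t$, and $\psi(s)\ge\rho s$ on $[0,t]$. So \eqref{eq:hyp} gives $h(P_V+P_V)\ge\rho h(P_V)$. Combining the last two bounds with Lemma~\ref{lem:split}(c), we get
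\[
h(P+P)\ge\Lambda\bigl(uw-h(Q^*)\bigr)+\rho(nt-\xi)-2\xi.
\]
The lemma now follows from \eqref{eq:deficit}.
\end{proof}

It remains to compare the gain from the endgame with the quadratic cost. This is an elementary inequality, which we verify in the appendix.

\begin{lemma}\label{lem:numeric}
There is $\delta>0$, depending only on $\lambda$, such that the following holds for all $\theta\in(0,1)$. Put
\[
t=\theta-c\varphi(\theta),\qquad\Lambda=\max\bigl(\Lambda_0,\theta-0.705\varphi(\theta)\bigr),\qquad u=t+(\lambda-c)\varphi(t)/\Lambda.
\]
Then $\Lambda\ge\lambda t$, and
\[
\mu:=\min\bigl\{F(u),\ F(t)+8(\lambda-c)\varphi(t)\bigr\}\ \ge\ 3\psi(t)+22c^3\varphi(\theta)^2+\delta\varphi(\theta).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be semistable with slope $\theta\in(0,1)$. Put $k=c\varphi(\theta)$ and write $\dd[X;X]=nk+\xi$, where $\xi\ge0$. Let $t,\Lambda,u,\mu$ be as in Lemma~\ref{lem:numeric}, so that $t=\theta-k$. We estimate $a=h((X+X)\wedge(X+X))$ from both sides.

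By Lemma~\ref{lem:move}, the slopes of $X+X$ are at least $\theta+k$, and they exceed this value by $\xi$ in total. The function $s-c\varphi(s)$ is $2$-Lipschitz on $[0,1]$, so \eqref{eq:hyp} gives
\begin{equation}\label{eq:aupper}
a\le n\bigl(\theta+k-c\varphi(\theta+k)\bigr)+2\xi=n\bigl(\psi(t)+2c^3\varphi(\theta)^2\bigr)+2\xi.
\end{equation}

Let $P$ be the family in Lemma~\ref{lem:endgame}, which as a source is $X\wedge X$. Its slopes are at most $t$ by Lemma~\ref{lem:move}, and $h(P)=nt-\xi$. Let $z_i$ be the slopes of $P^*$. Lemma~\ref{lem:endgame}, Lemma~\ref{lem:F} for $Q=P^*$, and Lemma~\ref{lem:spread} give
\[
11a\ge8n\psi(t)-32\xi+\sum_i\bigl(F(z_i)+8\Lambda(u-z_i)_+\bigr).
\]
For every $z\in[0,1]$ we have
\[
F(z)+8\Lambda(u-z)_+\ge\mu-6(t-z)_+.
\]
Indeed, this holds at $z=t$ and $z=u$ by the definition of $\mu$. It follows on $[t,u]$ by concavity, on $[u,1]$ by monotonicity, and on $[0,t]$ by the Lipschitz bound. Moreover, $\sum_i(t-z_i)_+\le\xi$ by \eqref{eq:lower} and \eqref{eq:dom}. Hence
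\[
11a\ge8n\psi(t)+n\mu-38\xi\ge11n\bigl(\psi(t)+2c^3\varphi(\theta)^2\bigr)+\delta n\varphi(\theta)-38\xi.
\]
Comparison with \eqref{eq:aupper} shows that $60\xi\ge\delta n\varphi(\theta)$.

Thus $\dd[X;X]\ge(c+\delta/60)\varphi(X)$ for all semistable sources, the slopes $0$ and $1$ being trivial. Splitting along the canonical flag extends this to all sources. So $c_*>c=\min(c_*,0.705)$, and therefore $c_*>0.705$.
\end{proof}

In particular, Lemmas~\ref{lem:mix} and~\ref{lem:bilinear} hold with $\lambda=1$.

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
Let $M=\mix(\bA,\bB)$. By Lemma~\ref{lem:HN}(d) there is a subspace $V$ with
\[
\dd[\bA;\bU_V]+\dd[\bB;\bU_V]=2\,\dd[M;\bU_V]\le2\varphi(M).
\]
Lemma~\ref{lem:mix} bounds this by $\frac2{0.634}\dd[\bA;\bB]$, and $2/0.634<3.16$. If the distributions agree, Theorem~\ref{thm:main} gives the constant $2/0.705<2.84$ instead.

For the lower bound, let $\bA$ and $\bB$ be bits that equal $1$ with probability $0.11$. Then $0.4999<\HH(\bA)<0.5$, so $2\,\dd[\bA;\bU_V]>0.4999$ for both subspaces of $\F_2$. The sum of two independent copies equals $1$ with probability $0.1958$ and has entropy less than $0.7135$. So $\dd[\bA;\bB]<0.2136$, and $0.4999/0.2136>2.34$.
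\end{proof}

\section{New Bound for the Covering Variant}

Let $A\subseteq G$ be nonempty with $|A+A|\le K|A|$, and let $X=\bU_A$. Then $\dd[X;X]\le\log K$, so Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:phiA}
\varphi(X)\le\frac{\log K}{0.705}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $V$ be the largest minimizer in Lemma~\ref{lem:HN}(d). The linear part of an affine symmetry of $A$ permutes the minimizers, so it preserves $V$. By \eqref{eq:dU} and \eqref{eq:phiA}, $\log(|A||V|)-2h(X_V)\le2.84\log K$. Finally, $h(X_V)\le\max_x\log|A\cap(V+x)|$.
\end{proof}

For covering we want a subspace of dimension $\lfloor\log|A|\rfloor$, and the canonical flag may jump over this dimension. We therefore take a subspace inside the jump. It need not have a large intersection with a translate of $A$, so Ruzsa's covering lemma, which finishes the proofs in \cite{GGMT,Liao}, would lose too much. Instead we apply Lemma~\ref{lem:bilinear} to a set of coset representatives.

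\begin{proof}[Proof of Theorem~\ref{thm:cover}]
We may assume $n\ge1$. Put $b=\log|A|$, and let $V^-<V^+$ be consecutive members of the canonical flag of $X$ with $\dim V^-\le b\le\dim V^+$. Choose any subspace $V$ between them with $\dim V=\lfloor b\rfloor$. Let $N$ be the number of cosets of $V$ that meet $A$. Choose one point of $A$ in each of these cosets, and let $T$ be uniform on the chosen points.

Let $X'$ and $T'$ be the blocks of $X$ and $T$ on $V^+/V^-$. The source $X'$ is semistable, with slope $\theta$ say. Define the non-negative numbers
\begin{align*}
r&=\dim(V^+/V^-),&y&=\dim V^+-b,&\tau&=h(T'),\\
\alpha&=h(X_{G/V^+}),&\beta&=\dim V^--h(X_{V^-}),&g&=h(X'+T')-\theta r.
\end{align*}
We have $\log N=h(T_{G/V})$. The difference $h(T_{G/V})-h(T_{G/V^+})$ is at most $\tau$, and also at most $\dim(V^+/V)\le y+1$. Since $X+T$ is supported on $A+A$, Lemma~\ref{lem:split}(c) for the flag $0\le V^-\le V^+\le G$ gives
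\[
\log K\ge h(X+T)-h(X)\ge g+h(T_{G/V^+})-\alpha.
\]
Consequently
\begin{equation}\label{eq:N}
\log N\le1+\log K+E,\qquad\text{where }E:=\alpha+\min(\tau,y)-g.
\end{equation}

The slopes of $X$ on $V^-$ exceed $\theta$, and those on $G/V^+$ are less than $\theta$. Hence
\[
\Phi:=\theta\beta+\theta(1-\theta)r+(1-\theta)\alpha\le\varphi(X).
\]
From $b=\dim V^--\beta+\theta r+\alpha$ we get $y=\beta+(1-\theta)r-\alpha$, and therefore
\begin{equation}\label{eq:Phi}
\alpha+\theta y=\Phi,\qquad(1-\theta)(r-y)=\Phi-\beta.
\end{equation}
We claim that $E\le1.4\,\Phi$. If $\theta>6/7$, then $E\le\alpha+y\le\Phi/\theta$. If $\theta<1/7$, then $g\ge\tau-\theta r$ gives $E\le\alpha+\theta r\le\Phi/(1-\theta)$. Both bounds suffice, so let $1/7\le\theta\le6/7$.

By concavity, $\varphi(T')\le r\varphi(\tau/r)$. For every $x$ we have $\varphi(\theta)+\varphi(x)\le\theta x+(1-\theta)(1-x)$, the difference being $(1-\theta-x)^2$. So Lemma~\ref{lem:bilinear} with $\lambda=1$ gives
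\[
\tau-g\le\theta\tau+\frac{\varphi(X')+\varphi(T')}5\le M(\tau),\qquad\text{where }M(x):=1.2\,\theta x+0.2(1-\theta)(r-x).
\]
The affine function $M$ has gradient $1.4\theta-0.2\in[0,1]$. If $\tau\le y$, then $\tau-g\le M(\tau)\le M(y)$. If $\tau>y$, then $y-g\le M(\tau)-(\tau-y)\le M(y)$. In both cases \eqref{eq:Phi} gives
\[
E\le\alpha+M(y)=\Phi+0.2\,\theta y+0.2(\Phi-\beta)\le1.4\,\Phi,
\]
as claimed. By \eqref{eq:phiA} and \eqref{eq:N},
\[
\log N\le1+\Bigl(1+\frac{1.4}{0.705}\Bigr)\log K\le1+2.986\log K.\qedhere
\]
\end{proof}

\begin{remark}
The factor $1.4$ comes only from the jump in the flag, and it disappears for large Cartesian powers. As in the proof, $A$ meets at most $2^\alpha K$ cosets of $V^+$ and at most $2^{\alpha+\theta r}K$ cosets of $V^-$. In $G^m$, take the product of $\lceil my/r\rceil$ copies of $V^-$ with copies of $V^+$ in the other coordinates. This subspace has size at most $|A|^m$. By \eqref{eq:phiA} and \eqref{eq:Phi}, at most $2^rK^{2.42m}$ of its cosets cover $A^m$.
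\end{remark}

\appendix
\section{Elementary Inequalities}

\begin{lemma}\label{lem:poly}
If $0\le e\le\frac12$ and $0\le p\le\frac14$, then
\[
\max\Bigl\{e,\ 0.634p,\ \tfrac14\bigl(1.933p+(1.553+1.788p)e-0.665e^2\bigr)\Bigr\}\ge0.6p+1.4e^2.
\]
\end{lemma}
\begin{proof}
Suppose that the first two entries are less than the right side. Then $e<0.15+1.4e^2$, so $e<3/14$. Also $p<41.2e^2$, so $e>0$. We must show that
\[
q:=1.553e-6.265e^2-(0.467-1.788e)p
\]
is non-negative. Note that $0.467-1.788e>0$.

If $e\ge0.078$, then $p\le\frac14$ gives $q\ge2e-6.265e^2-0.11675$. This concave function exceeds $0.001$ at both $e=0.078$ and $e=3/14$. If $e\le0.078$, then $p<41.2e^2$ gives $q/e\ge1.553-25.51e+73.6e^2$. This function decreases on $[0,0.078]$ and exceeds $0.01$ at $e=0.078$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:numeric}]
In this proof $\lambda\in(0,1]$ is a variable, with $c=0.705\lambda$ and $\eta=0.519\lambda$. Note that $\Lambda$ depends only on $\theta$. If $\theta\le\frac12$, then $\lambda t\le\theta<\Lambda_0$. If $\theta\ge\frac12$, then $\lambda t=\lambda\theta-0.705\lambda^2\varphi(\theta)$ increases with $\lambda$, so it is at most $\theta-0.705\varphi(\theta)$. This proves $\Lambda\ge\lambda t$.

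Put $\kappa=(\lambda-c)/\Lambda\le\eta$, so that $u=t+\kappa\varphi(t)$. Define
\begin{align*}
\Pi&=(1-c+c\theta)(1+c\theta),\\
E_1&=3\kappa\bigl(1+c(1-t-u)\bigr)+\eta(1-cu)\bigl(1+\kappa(1-t)\bigr)(1-\kappa t),\\
E_2&=\eta(1-ct)+8(\lambda-c).
\end{align*}
Direct substitution gives $\varphi(t)=\Pi\varphi(\theta)$ and
\[
F(u)-3\psi(t)=E_1\varphi(t),\qquad F(t)+8(\lambda-c)\varphi(t)-3\psi(t)=E_2\varphi(t).
\]
The functions $\Pi,E_1,E_2$ are continuous for $\theta\in[0,1]$. By compactness it suffices to prove
\begin{equation}\label{eq:strict}
\Pi E_i>22c^3\varphi(\theta)\qquad(0\le\theta\le1,\ i=1,2).
\end{equation}

\emph{Reduction to $\lambda=1$.} Fix $\theta$, and let a dot denote the operator $\lambda\,\partial/\partial\lambda$. Then
\[
\dot t=-c\varphi(\theta)\in[-0.18,0],\qquad\dot u=\bigl(1+\kappa(1-2t)\bigr)\dot t+\kappa\varphi(t)\ge-0.28.
\]
Every factor $x$ in the definitions above is positive. Using $c\le0.705$, $\kappa\le0.52$ and $t,u\in[0,1]$, we obtain these upper bounds for $\dot x/x$:
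\[
\begin{array}{l|c@{\qquad\qquad}l|c}
x&\text{bound}&x&\text{bound}\\\hline
1-c+c\theta&0&1-cu,\ \ 1-ct&0.68\\
1+c\theta&0.42&1+\kappa(1-t)&0.42\\
\eta,\ \ \kappa,\ \ \lambda-c&1&1-\kappa t&0.21\\
1+c(1-t-u)&1&&
\end{array}
\]
Each $\Pi E_i$ is a sum of two products of these factors, and in each product the bounds add up to at most $2.73$. So $\Pi E_i/\lambda^3$ decreases with $\lambda$, and we may assume $\lambda=1$. From now on $c=0.705$, $22c^3<7.71$, $\Lambda=\max(\Lambda_0,t)$, and
\[
t=0.295\theta+0.705\theta^2,\qquad\Pi=0.295+0.912975\theta+0.497025\theta^2.
\]

\emph{The case $i=2$.} Here $E_2=2.36+0.519(1-ct)$. The quadratic $\Pi-2.9\varphi(\theta)$ has negative discriminant, so it is positive. For $\theta\le\frac12$ we have $E_2>2.69$, and $2.69\cdot2.9>7.71$. For $\theta\ge\frac12$ we have $\Pi E_2\ge0.875\cdot2.36>7.71/4$.

\emph{The case $i=1$ with $t\le\Lambda_0$.} Here $\theta<0.72$ and $\kappa=\eta=0.519$. Regard $E_1$ as a function of $t$. Since $u$ is concave and increasing in $t$, the first term of $E_1$ is convex. The second term is a product of positive, decreasing, convex functions, so it is convex too. At $t=0.3$ we have $u=0.40899$, $E_1>2.3$ and $-3.36<dE_1/dt<-3.35$. The tangent line at this point gives $E_1\ge3.3-3.36t$. Multiplying out and rounding the coefficients down,
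\[
\Pi E_1-7.71\varphi(\theta)\ge0.9735-4.99\theta+7.746\theta^2-2.656\theta^3-1.178\theta^4.
\]
Put $x=\theta-0.46\in[-0.46,0.26]$. The right side equals
\[
a_0+a_1x+x^2\bigl(2.5851312-4.82352x-1.178x^2\bigr),
\]
where $a_0>0.0058$ and $|a_1|<0.009$. The bracket is concave and exceeds $1$ at both ends of the interval. So the whole expression is at least $0.0058-0.009|x|+x^2$, which is positive.

\emph{The case $i=1$ with $t>\Lambda_0$.} Here $\theta>0.7$ and $\Lambda=t$. Put $y=1-t=(1-\theta)(1+c\theta)<0.44$. Then $u=1-cy$ and $(1-c+c^2y)(1-cy)\ge1-c$, so
\begin{align*}
tE_1&=3(1-c)\bigl(1-c+c(1+c)y\bigr)+0.519c\,(1-c+c^2y)(1-cy)\\
&\ge0.369+1.06y.
\end{align*}
Since $\theta\Pi=t(1+c\theta)$ and $1+c\theta\ge1.4935$, this gives
\[
\theta\,\Pi E_1\ge0.551+2.364(1-\theta).
\]
On $[0.7,1]$ we have $\theta^2\le1.7\theta-0.7$, and hence
\[
(1-\theta)(7.71\theta^2-2.364)\le(1-\theta)(13.107\theta-7.761)\le\frac{5.346^2}{4\cdot13.107}<0.546.
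\]
Therefore $\theta\,\Pi E_1>7.71\theta^2(1-\theta)$. This completes the proof of \eqref{eq:strict}.
\end{proof}

\end{document}
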